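# A categorification, down to points, of Quinn's finite total homotopy TQFT and of every TQFT with semisimple sphere algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** Faria Martins and Porter categorified Quinn's finite total homotopy TQFT to a once-extended TQFT. We show that no homotopy finite space is needed for such a categorification, and that the process continues down to points. Over an algebraically closed subfield of $\mathbb C$, and in every dimension $d\ge2$, a TQFT has a once-extension with values in superalgebras if, and only if, its algebra on the sphere $S^{d-1}$ is semisimple. In that case it has a full extension, unique up to equivalence, with values in a semisimple $d$-category that does not depend on the TQFT. We also determine when ordinary algebras suffice for the once-extension. They do for unitary theories, including Quinn's, but not in general.

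## Introduction

In his 1995 lecture notes [Q], Quinn attached to each homotopy finite space $\mathbf B$ a TQFT, $\mathcal Q_{\mathbf B}$, defined in every dimension. Faria Martins and Porter [FMP] proved that it is the top level of a once-extended TQFT,
$$2\mathcal Q_{\mathbf B}\colon \mathbf{2Cob}^n\to\mathbf{Mor},$$
where $\mathbf{Mor}$ is the bicategory of algebras, bimodules and bimodule maps. They expected that this could be categorified further, perhaps fully.

Their construction rests on the function spaces $\mathbf B^\Sigma$. A general TQFT has no such spaces behind it, and assigns nothing to a manifold of codimension two. Our aim is to decide which TQFTs can nevertheless be categorified, how far, and in how many ways.

### The statement

Fix $n\ge0$, put $d=n+2$, and let $\kappa$ be an algebraically closed subfield of $\mathbb C$. Manifolds are smooth, and are either all unoriented, as in [FMP], or all oriented. A *TQFT* is a symmetric monoidal functor $Z\colon\mathbf{Cob}^{n+1}\to\mathbf{Vect}$, from closed $(n+1)$-manifolds and $d$-dimensional cobordisms to finite dimensional vector spaces. Its *sphere algebra* is the commutative Frobenius algebra $O=Z(S^{n+1})$.

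Let $\mathbf{Bord}_d$ be the $(\infty,d)$-category of bordisms [Lu, CS]. Write $\Omega$ for the passage to endomorphisms of the unit object. An *extension of $Z$ of depth $k$* is a symmetric monoidal functor $F$ defined on $\Omega^{d-k}\mathbf{Bord}_d$, together with a monoidal isomorphism $\Omega^{k-1}F\cong Z$. Depth $2$ means once-extended, and depth $d$ means fully extended.

Let $\mathbf{sMor}$ be the Morita bicategory of superalgebras. In Theorem 20 we construct semisimple symmetric monoidal $k$-categories with duals, $\mathcal W_k$, such that $\Omega\mathcal W_{k+1}=\mathcal W_k$. The first, $\mathcal W_1$, is the category $\mathbf{sVect}$ of super vector spaces. The second, $\mathcal W_2\subset\mathbf{sMor}$, consists of separable superalgebras and finite dimensional bimodules.

**Main Theorem.** *For a TQFT $Z$, the following are equivalent.*

1. *The sphere algebra of $Z$ is semisimple.*
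2. *$Z$ has a once-extension $\mathbf{2Cob}^n\to\mathbf{sMor}$.*
3. *$Z$ has a full extension $\mathbf{Bord}_d\to\mathcal W_d$.*

*When these hold, for each $2\le k\le d$ there is exactly one extension of depth $k$ with values in $\mathcal W_k$, up to equivalence.*

This applies to every unitary TQFT, and to every TQFT with $\dim Z(S^{n+1})=1$. For Quinn's TQFT, it shows that $2\mathcal Q_{\mathbf B}$ is the only categorification in $\mathbf{sMor}$, and that it continues uniquely to points (Corollary 23). The construction in [FMP] also works over $\mathbb Q$ and gives explicit formulae. We do not recover those two features.

### Earlier work

For finite homotopy theories, a fully extended version was sketched in [FHLT] and has been developed using higher semiadditivity; see [Ha] and [ASY, §4]. These constructions start from a space of fields.

Starting from a bare TQFT, the extension problem was understood for $d=2$ [SP], and for invertible theories [FH, St]. For $d=3$, oriented theories already known to be once-extended are of Reshetikhin–Turaev type [BDSV, Lim], and such theories are extended to points in [FST]. The implication (2)⇒(1) is known; see [BDSV, Re, RSP]. The preceding step, from partition functions to state spaces, is treated for unitary theories in [MW].

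The target has its own history. Freed and Hopkins [FH] proposed that its Picard spectrum should be the character dual of the sphere spectrum. Johnson-Freyd and Reutter [JFR] have announced such a target, built by successive graded extensions and receiving maps from semisimple higher categories. A construction for $k=3$ is in [FST]. Those ideas are theirs, and Chapter 2 claims no priority for them. We give proofs because we know of no written account covering all $k$.

### The argument in outline

The main new step is in Chapter 1: semisimplicity spreads from the sphere to the algebra of every manifold. Otherwise some state spaces would grow factorially, whereas dimensions in a TQFT grow at most exponentially. The device of playing these two rates against each other comes from Etingof and Penneys [EP], following Deligne.

Chapter 2 shows that a semisimple symmetric monoidal higher category with top level $\mathbf{Vect}$ is a tower of graded extensions, and constructs $\mathcal W_k$. Chapter 3 linearises $\mathbf{Bord}_d$ along $Z$ and maps the resulting tower to $\mathcal W_d$, one level at a time. The cobordism hypothesis is not used.

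# Chapter 1. The geometric underpinning

## 1. Conventions: the algebras attached to a TQFT

Corners are smoothed without comment, and $\overline M$ denotes $M$ with the opposite orientation, if it has one. For a compact $d$-manifold $N$, put $\mathcal O(N)=Z(\partial N)$. Disjoint embeddings of $d$-manifolds $N_i$ in the interior of $N$ give a map $\bigotimes\mathcal O(N_i)\to\mathcal O(N)$, by applying $Z$ to their complement. We call this *insertion*. It is invariant under isotopy.

**Definition 1.** For a compact $(n+1)$-manifold $M$, let $A_M=\mathcal O(M\times I)$, with product given by stacking along $I$. Let $\varepsilon_M(x)\in\kappa$ be obtained by inserting $x$ into $\partial(M\times D^2)$, along $M$ times an arc of $\partial D^2$. For a compact $n$-manifold $P$, put $R_P=A_{P\times I}$ and $\varepsilon_P=\varepsilon_{P\times I}$.

The form $\varepsilon_M(xy)$ is the duality pairing of $Z(\partial(M\times I))$, so $A_M$ is a symmetric Frobenius algebra. Each $R_P$ is commutative. We have $R_{D^n}=O$ and $R_{P\sqcup P'}=R_P\otimes R_{P'}$, and $R_\Sigma=Z(\Sigma\times S^1)$ for closed $\Sigma$.

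A codimension zero embedding $M'\subset M$ induces an algebra map $\iota\colon A_{M'}\to A_M$. Let $E\colon A_M\to A_{M'}$ be its adjoint. It is an $A_{M'}$-bimodule map, and $\varepsilon_{M'}E=\varepsilon_M$. A collar gives a central map $\iota\colon R_{\partial M}\to A_M$.

The *handle element* $h_P\in R_P$ is the product applied to the copairing. A commutative Frobenius algebra is semisimple exactly when its handle element is invertible. We also use the following test.

$(*)$ *A commutative Frobenius algebra is semisimple if $\varepsilon(f)=0$ whenever $f^2=0$.*

Indeed, $f^2=0$ then gives $\varepsilon(fg)=0$ for all $g$, so $f=0$.

For $1\le j\le d-1$, let $c_j\in O$ be the value of $Z$ on $S^j\times S^{d-j}$ with a ball removed. Thus $c_1$ is the handle element of $O$.

**Lemma 2.**

(a) *If $M$ is obtained from $M'$ by attaching a $j$-handle, $j\geq1$, then $\iota E(1)$ is $c_j$, inserted at a point of the handle.*

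(b) *For two disjoint handles, the map $\iota$ for one commutes with the map $E$ for the other.*

(c) *Let $P\subset\Sigma$ have codimension zero. Let $M\subset\Sigma\times S^1$ be obtained from $\Sigma\times I$ by attaching $P\times I$ along $P\times\partial I$. Then $\varepsilon_M(\iota y)=\varepsilon_\Sigma(y\,\iota h_P)$ for $y\in R_\Sigma$.*

*Proof.* Suppose that $M=M'\cup_KV$. Then $\partial(M\times D^2)$ is obtained from $\partial(M'\times D^2)$ by replacing $K\times D^2$ with the rest of $\partial(V\times D^2)$. So $E(1)$ is the insertion, along $K\times D^2$, of the value of $Z$ on that remaining piece.

If $V$ is a handle, this insertion is surgery on its attaching sphere. In $M\times I$ that framed sphere is standard, so the surgery adds a connected summand $S^j\times S^{d-j}$. This proves (a). In (c), the remaining piece is $\partial(P\times D^3)$ with two copies of $P\times D^2$ removed, and its value is the copairing of $R_P$.

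For (b), $\iota$ is given by the trace of a surgery on $\partial(M'\times I)$, and $E$ by the reversed trace. Disjoint surgeries commute. ∎

The next lemma is the Cardy argument of Moore and Segal [MS].

**Lemma 3.** *Let $\partial M=\Sigma$, with $R_\Sigma$ semisimple, and let $e\in R_\Sigma$ be a primitive idempotent. Then $\iota(e)A_M$ is a matrix algebra, of some size $N\ge0$, and $\varepsilon_M(\iota e)=\pm N\sqrt{\varepsilon_\Sigma(e)}$.*

*Proof.* Let $a_i,a^i$ be dual bases of $A_M$. The number $\sum_i\varepsilon_M(a_ixa^iy)$ is the trace of $a\mapsto yax$. It is therefore the value of $Z$ on $\partial(M\times I)\times S^1$, with $x$ and $y$ inserted in the two copies of $M\times S^1$. Cutting along $\Sigma\times S^1$ instead gives $\varepsilon_\Sigma(E(x)E(y))$. Hence $\sum_i a_ixa^i=\iota E(x)$.

On $A=\iota(e)A_M$, this reads
$$\sum_i a_ixa^i=\frac{\varepsilon_M(x)}{\varepsilon_\Sigma(e)}\,1_A .$$
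If $A\neq0$, choose $x$ making the right side $1_A$. Then $\sum a_ix\otimes a^i$ is a separability element. So $A$ is a product of matrix algebras, with $\varepsilon_M=\sum_b\lambda_b\mathrm{Tr}_b$. The left side equals $\sum_b\lambda_b^{-1}\mathrm{Tr}_b(x)1_b$. Thus there is just one factor, and $\lambda_b^2=\varepsilon_\Sigma(e)$. ∎

Write $Z'=Z(-\times S^1)$. This is a TQFT of dimension $d-1$.

**Lemma 4.** *Let $n\geq 1$, and let $Y,Y'$ be closed connected $(n+1)$-manifolds. Then $\dim Z(Y\mathbin{\#}mY')$ grows at most exponentially in $m$.*

*Proof.* Write this manifold as a composite $V_1V^mV_0$, where $V\colon S^n\to S^n$ is $Y'$ with two balls removed. The dimension is the number $Z'(V_1)Z'(V)^mZ'(V_0)$. ∎

## 2. From the sphere to all manifolds

Throughout this section $O$ is semisimple. In Lemmas 5, 6 and 8, we take $n\ge1$.

**Lemma 5.** *Let $M$ be connected, with $\partial M=S^n$. If $f\in A_M$ and $f^2=0$, then $\varepsilon_M(f)=0$.*

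*Proof.* Form $M_m$ by replacing $m$ small balls in $D^{n+1}$ with copies of $M$. Inserting $f$ in the $a$-th copy gives commuting elements $f_a\in A_{M_m}$. Put $\phi=f_1\cdots f_m$.

Let $t\in O$ be the value of $Z$ on $\partial(M\times D^2)$, with $f$ inserted and a ball removed. The manifold $\partial(M_m\times D^2)$ is a connected sum of $m$ copies of $\partial(M\times D^2)$. So, for $x\in O$ inserted near $\partial M_m$,
$$\varepsilon_{M_m}(x\phi)=\varepsilon_O(xt^m).$$
Suppose that $\varepsilon_M(f)=\varepsilon_O(t)$ is non-zero. Then $t^m\ne0$, as $O$ is reduced, and we can choose $x$ with $\varepsilon_{M_m}(x\phi)\neq0$.

Since $n+1\ge2$, any permutation $\sigma$ of the balls is realised by an isotopy of $D^{n+1}$. This gives a diffeomorphism of $M_m$ fixing the boundary. Its mapping cylinder is an invertible element $\beta_\sigma\in A_{M_m}$, with $\beta_\sigma f_a=f_{\sigma(a)}\beta_\sigma$.

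For $\sigma\ne\tau$, put $\beta=\beta_\sigma\beta_\tau^{-1}$. There are $a\ne b$ with $\beta f_a=f_b\beta$. Write $\phi=f_af_b\phi'$. By cyclicity,
$$\varepsilon(x\phi\beta)=\varepsilon(xf_b\phi'\beta f_a)=\varepsilon(xf_b^2\phi'\beta)=0 .$$
The matrix $\varepsilon(x\phi\beta_\sigma\beta_\tau^{-1})$ is thus diagonal and invertible, so $\dim A_{M_m}\ge m!$. But $\partial(M_m\times I)$ is the connected sum of $m$ copies of $\partial(M\times I)$. This contradicts Lemma 4. ∎

**Lemma 6 (The top handle).** *Let $\Sigma$ be closed and connected, and let $P$ be $\Sigma$ with an open ball removed. If $R_P$ is semisimple, so is $R_\Sigma$. In particular, $R_{S^n}$ is semisimple.*

*Proof.* The manifold $M$ of Lemma 2(c) has boundary $S^n$, and $h=\iota h_P$ is invertible. If $f^2=0$ in $R_\Sigma$, then $\varepsilon_\Sigma(f)=\varepsilon_M(\iota(fh^{-1}))=0$, by Lemma 5. Now apply $(*)$. ∎

**Lemma 7.** *Each $c_j$ is invertible.*

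*Proof.* We use induction on $d$. For $d=2$ there is only the handle element $c_1$. Let $d\ge3$.

We first show that the sphere algebra of $Z'$ is semisimple. Its underlying vector space is $R_{S^n}$. Its product is $\mu=Z'(W)$, where $W$ is the $(n+1)$-dimensional pair of pants. By Lemma 6, the vectors $e/\sqrt{\varepsilon(e)}$, for $e$ primitive in $R_{S^n}$, form an orthonormal basis for $\varepsilon(xy)$. By Lemma 3, applied to $W$, the matrix of $\mu$ in this basis has integer entries.

The coproduct is given by the mirror image of $W$, so it is the transpose $\mu^{T}$. As $\mu$ is real and surjective, $\mu\mu^T$ is positive definite. This operator is multiplication by the handle element, which is therefore invertible.

By induction, the elements $c'_a$ belonging to $Z'$ are invertible for $1\le a\le d-2$. The sphere algebra of $Z'$ is $A_{D^n\times S^1}$, and the standard embedding $D^n\times S^1\subset D^{n+1}$ maps it to $O$.

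Put $b=d-1-a$, and let $N$ be $S^a\times S^b$ with a ball removed. The image of $c'_a$ is the value of $Z$ on the punctured manifold $\partial(N\times D^2)$. Now $N\times D^2$ is a ball with two trivially attached handles, of indices $a$ and $b$. Hence
$$\partial(N\times D^2)=(S^a\times S^{b+1})\mathbin{\#}(S^{a+1}\times S^b).$$
So $c_ac_{a+1}$ is invertible for each $a$, which proves the lemma. ∎

**Lemma 8 (The other handles).** *Let $P=P'\cup(D^j\times D^{n-j})$, with $P'$ connected and $1\le j\le n-1$. If $R_{P'}$ is semisimple, so is $R_P$.*

*Proof.* We use parallel copies of the handle. Regard $U=D^{n-j}\times I$ as a cube, of dimension at least $2$. For a family $G$ of disjoint little cubes in $U$, labelled by a finite set $S$, put
$$M_G=(P'\times I)\cup(D^j\times G),\qquad R(S)=A_{M_G}.$$

This Frobenius algebra is canonically independent of $G$. Any two families are joined by a path, which identifies the algebras. Different paths give the same identification, because $M_G\times I$ is defined equally well for families in $U\times I$, and these form a simply connected space.

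Taking $G$ of the form $G_0\times I$ shows that $R(S)$ is commutative. We have $R(\emptyset)=R_{P'}$ and $R(\mathrm{pt})=R_P$. Sliding handles shows that each further cube adds a connected summand $S^j\times S^{d-1-j}$ to $\partial(M_G\times I)$. By Lemma 4, $\dim R(S)$ grows at most exponentially in $|S|$.

Given $\alpha\colon S\to S'$, choose families $G\subset G'$ with the cube $a$ inside the cube $\alpha(a)$. The space of choices is connected, so we obtain algebra maps $\alpha_*\colon R(S)\to R(S')$, functorially in $\alpha$. For $f\in R_P$ and $a\in S$, let $f_a\in R(S)$ be the image of $f$ under the inclusion of $a$.

Suppose that $\alpha$ just identifies two elements $a$ and $b$. Filling the gap between two adjacent cubes attaches a $(j+1)$-handle. Let $\delta_{a,b}\in R(S)$ be the corresponding element $E(1)$. Then $\delta_{a,b}\,y=E(\alpha_*y)$. With Lemmas 2(a) and 7, this gives
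$$\delta_{a,b}f_a=\delta_{a,b}f_b,\qquad \alpha_*\delta_{a,b}\ \text{ is invertible}.\tag{1}$$

Now let $f^2=0$, and suppose that $E(f)\in R_{P'}$ is non-zero. Put $S=\{1,\dots,m\}$. By Lemma 2(b), the map $E\colon R(S)\to R(\emptyset)$ sends $f_1\cdots f_m$ to $E(f)^m$. As $R_{P'}$ is reduced, $f_1\cdots f_m\neq0$.

Let $S'=\{1',\dots,m'\}$. For a permutation $\sigma$ of $S$, put
$$u_\sigma=\prod_{a\in S}\delta_{a,\sigma(a)'}\,f_a\ \in R(S\sqcup S').$$
Let $p_\tau\colon S\sqcup S'\to S$ send both $a$ and $\tau(a)'$ to $a$. By (1), $(p_\sigma)_*u_\sigma$ is a unit times $f_1\cdots f_m$, so it is non-zero.

If $\tau\ne\sigma$, choose $a$ with $b=\tau^{-1}\sigma(a)\ne a$. By (1), the factor $f_a$ in $(p_\tau)_*u_\sigma$ may be replaced by $f_b$. The result is divisible by $f_b^2=0$.

The $u_\sigma$ are therefore linearly independent, so $\dim R(S\sqcup S')\ge m!$, a contradiction. Hence $\varepsilon_P(f)=\varepsilon_{P'}(Ef)=0$, and $(*)$ applies. ∎

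**Theorem 9.** *Suppose that $O$ is semisimple, and let $\Sigma$ be any closed $n$-manifold. Then $R_\Sigma$ is semisimple. For compact manifolds $M_1,\dots,M_r$ with boundary $\Sigma$, so is the algebra*
$$\bigoplus_{a,b}Z(\overline{M_a}\cup_\Sigma M_b),$$
*whose product is given by gluing, as in $A_M$.*

*Proof.* We may take $\Sigma$ connected in the first claim, which is immediate for $n=0$. For $n\ge1$, choose a handle decomposition with one $0$-handle and one $n$-handle, and apply Lemmas 8 and 6.

By Lemma 3, each diagonal corner $A_{M_a}$ of the displayed algebra is semisimple, so it meets the radical trivially. Let $u$ be a radical element in the $(a,b)$ corner, and let $v$ be in the $(b,a)$ corner. Then $vu$ is radical and diagonal, so it is zero. The pairing $\varepsilon(vu)$ is the duality pairing, so $u=0$. ∎

# Chapter 2. The categorical underpinning

## 3. Conventions on linear higher categories

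We use enriched $\infty$-categories [GH]. Let $\mathcal V$ be presentably symmetric monoidal, and let $\mathcal P(\mathcal C)$ be the presentable $\mathcal V$-module of presheaves on a small $\mathcal V$-category $\mathcal C$. A presheaf $X$ is *atomic* if $\mathrm{Hom}(X,-)$ preserves colimits and tensors with objects of $\mathcal V$. The atomic presheaves form the *Cauchy completion* of $\mathcal C$.

We take the following facts from [Hi, BM, RZ, Ra].

- Small Cauchy complete $\mathcal V$-categories form a presentably symmetric monoidal $\infty$-category.
- Completion is a symmetric monoidal left adjoint to the inclusion.
- On Cauchy complete categories, $\mathcal P$ is symmetric monoidal, conservative and preserves colimits.

**Definition 10.** Let $\mathbf C_0$ be the category of all $\kappa$-vector spaces. A *linear $k$-category* is a category enriched in $\mathbf C_{k-1}$, and $\mathbf C_k$ consists of the small Cauchy complete ones. A *$k$-ring* is a commutative algebra in $\mathbf C_k$.

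A set of objects *generates* $\mathcal C\in\mathbf C_k$ if $\mathcal C$ is the completion of the full subcategory on that set. For $k=0$, read "spans". Tensor products and colimits in $\mathbf C_k$ are generated by the images of the objects of their constituents.

The functor $\Omega$, from $(k+1)$-rings to $k$-rings, has a left adjoint $\mathcal R\mapsto\mathcal R[1]$. It completes the one-object category with endomorphisms $\mathcal R$, so $\mathcal R[1]$ consists of the dualisable $\mathcal R$-modules in $\mathbf C_k$. Its iterates are written $\mathcal R[j]$. The initial $k$-ring is $\kappa[k]$, and $\kappa[1]=\mathbf{Vect}$. The $2$-ring $\mathbf{sVect}[1]$ is the bicategory of separable superalgebras and finite dimensional bimodules.

For an object or morphism $X$ of degree less than $k$, let $\Lambda(X)$ be the $\kappa$-algebra of endomorphisms of its iterated identity of degree $k-1$. It is commutative if $X$ has degree at most $k-2$.

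Each $\mathbf C_k$ is semiadditive, so modules over a product of rings split. Consequently, Cauchy complete categories have finite direct sums, and an idempotent of $\Lambda(X)$ splits $X$ as a direct sum. For an object $X$, the idempotent deloops to an action of $(\kappa\times\kappa)[k-1]=\kappa[k-1]\times\kappa[k-1]$, and summands of atomic presheaves are atomic.

We need one base change formula. Let $\mathcal R\to\mathcal R'$ be a map of $(k-1)$-rings, and let $\mathcal C$ be an $\mathcal R[1]$-module in $\mathbf C_k$. Then $\mathcal C'=\mathcal C\otimes_{\mathcal R[1]}\mathcal R'[1]$ is generated by the objects of $\mathcal C$, and
$$\mathrm{Hom}_{\mathcal C'}(X,Y)\simeq\mathrm{Hom}_{\mathcal C}(X,Y)\otimes_{\mathcal R}\mathcal R'.\tag{2}$$
Indeed, $\mathcal P(\mathcal C')$ is the category of $\mathcal R'$-modules in $\mathcal P(\mathcal C)$. The left side is thus $\mathrm{Hom}(X,Y\otimes_{\mathcal R}\mathcal R')$, and $X$ is atomic.

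## 4. Condensates

The notions in this section are due to Gaiotto and Johnson-Freyd [GJF], and to Douglas and Reutter [DR] for $k=2$. We prove what is needed in the present setting.

**Definition 11 (Condensate).** For objects of a linear $k$-category, write $Y\lhd X$, and call $Y$ a *condensate* of $X$, if there are $f\colon X\to Y$ and $g\colon Y\to X$ with $\mathrm{id}_Y\lhd fg$ in $\mathrm{End}(Y)$. For $k=0$, $\lhd$ means equality.

For $k=1$ a condensate is a retract. The relation is preserved by linear functors and by passage to opposite categories.

Suppose that $\mathcal A\lhd\mathcal B$ in $\mathbf C_k$, where $k\geq1$, by means of $f$ and $g$. Choose $s\colon\mathrm{id}\to fg$ and $t\colon fg\to\mathrm{id}$ with $\mathrm{id}\lhd ts$. The maps $u\mapsto g(u)$ and $v\mapsto t_{y'}f(v)s_y$ compose to $u\mapsto(ts)_{y'}u$. They therefore show that
$$\mathrm{Hom}_{\mathcal A}(y,y')\lhd\mathrm{Hom}_{\mathcal B}(gy,gy').\tag{3}$$

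**Lemma 12.** *Let $Y\lhd X$. A natural transformation of linear functors that is invertible at $X$ is invertible at $Y$.*

*Proof.* We must show that, in the arrow category of a linear $k$-category, a condensate $a$ of an equivalence $b$ is an equivalence. By the Yoneda lemma, we may take $a\colon\mathcal A\to\mathcal A'$ and $b$ to be arrows of $\mathbf C_{k-1}$. For $k=1$, a retract of an isomorphism is an isomorphism. We proceed by induction.

The construction of (3) is natural. It exhibits the map induced by $a$ on each Hom object as a condensate of one induced by $b$. So $a$ is fully faithful, by induction.

Each $y\in\mathcal A'$ is a condensate of $fg(y)$, which lies in the image of $a$. By induction again, restriction $\mathcal P(\mathcal A')\to\mathcal P(\mathcal A)$ is conservative. Its left adjoint $\mathcal P(a)$ is fully faithful, and hence an equivalence. Therefore $a$ is an equivalence. ∎

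In particular, a condensate of an atomic presheaf is atomic: apply the lemma to the comparison maps for colimits and tensors.

**Lemma 13.** *The subcategory of $\mathcal C\in\mathbf C_k$ generated by a set $S$ consists of the condensates of finite sums of objects of $S$.*

*Proof.* By Lemma 12, adjoining such a condensate to $S$ does not change the presheaf category. So it lies in the subcategory generated by $S$.

Conversely, let $Y$ be atomic in $\mathcal P(S)$. Apply $\mathrm{Hom}(Y,-)$ to the bar resolution of $Y$ by representables. This shows that $\mathrm{End}(Y)$ is generated by composites $Y\to X\to Y$, with $X\in S$. By induction on $k$, $\mathrm{id}_Y$ is a condensate of a finite sum of such composites. Thus $Y\lhd\bigoplus X_i$. ∎

**Lemma 14.** *A $1$-morphism $\psi\colon Y\to Y'$ in a linear $k$-category, $k\ge2$, has a right adjoint in each of these cases.*

(a) *$\psi\lhd\varphi$ in $\mathrm{Hom}(Y,Y')$, and $\varphi$ has a right adjoint.*

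(b) *$\psi\lhd\varphi$ in the arrow category, and $\varphi$ has a right adjoint.*

(c) *$i'\psi$ has a right adjoint, where $\mathrm{id}_{Y'}\lhd r'i'$ for some $r'$.*

*The same holds for left adjoints, and in the opposite category.*

*Proof.* In each case we find $\gamma\colon Y'\to Y$, $\eta\colon\mathrm{id}\to\gamma\psi$ and $\epsilon\colon\psi\gamma\to\mathrm{id}$ such that $\mathrm{id}_\psi\lhd\tau$, where $\tau=(\epsilon\psi)(\psi\eta)$.

In (a), take $\gamma=\varphi^R$, and compose the unit and counit of $\varphi$ with the given maps $\varphi\rightleftarrows\psi$. Then $\tau$ is the composite $\psi\to\varphi\to\psi$.

In (b), let $(i,i')\colon\psi\to\varphi$ and $(r,r')\colon\varphi\to\psi$ be the given maps. Let $(s,s')\colon\mathrm{id}\to(ri,r'i')$ and $(t,t')\colon(ri,r'i')\to\mathrm{id}$ be those of the next stage. Take $\gamma=r\varphi^Ri'$, with
$$\eta\colon\ \mathrm{id}\xrightarrow{s}ri\to r\varphi^R\varphi i\simeq\gamma\psi,\qquad \epsilon\colon\ \psi\gamma\simeq r'\varphi\varphi^Ri'\to r'i'\xrightarrow{t'}\mathrm{id}.$$
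The triangle identity for $\varphi$ gives $\tau\simeq\psi(ts)$.

In (c), choose $s'\colon\mathrm{id}\to r'i'$ and $t'\colon r'i'\to\mathrm{id}$ with $\mathrm{id}\lhd t's'$. Take $\gamma=(i'\psi)^Ri'$, let $\eta$ be the unit, and let $\epsilon$ be
$$\psi\gamma\xrightarrow{s'}r'i'\psi(i'\psi)^Ri'\to r'i'\xrightarrow{t'}\mathrm{id}.$$
Then $\tau\simeq(t's')\psi$.

Now let $x\colon V\to Y'$. On $\mathrm{Hom}(V,Y)$, the maps $\eta$ and $\epsilon$ give maps of presheaves
$$\mathrm{Hom}(\psi-,x)\to\mathrm{Hom}(-,\gamma x)\to\mathrm{Hom}(\psi-,x),$$
whose composite is precomposition with $\tau$. The first presheaf is thus a condensate of a representable one. It is atomic, so it is represented by some $\rho(x)$.

These maps commute with whiskering by any $z\colon V'\to V$. So the comparison $\rho(x)z\to\rho(xz)$ is a condensate of the equivalence $(\gamma x)z\to\gamma(xz)$, and is invertible by Lemma 12. Hence $\rho(\mathrm{id}_{Y'})$ is right adjoint to $\psi$. The last assertion follows by reversing $2$-morphisms or $1$-morphisms. ∎

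**Definition 15.** For $k\ge1$, call $\mathcal C\in\mathbf C_k$ *semisimple* if its $j$-morphisms have both adjoints for $0<j<k$, and its $(k-1)$-morphisms have finite dimensional semisimple endomorphism algebras. A $k$-ring is *semisimple* if, in addition, its objects are dualisable.

**Lemma 16.**

(a) *In $\mathbf C_k$, a condensate of a semisimple category is semisimple.*

(b) *Let $S$ generate $\mathcal C\in\mathbf C_k$, where $k\ge2$. Suppose that, for $X,X'\in S$, the category $\mathrm{Hom}(X,X')$ is semisimple and is generated by $1$-morphisms having both adjoints. Then $\mathcal C$ is semisimple.*

(c) *In a $k$-ring generated by dualisable objects, all objects are dualisable.*

*In particular, if $\mathcal R$ is a semisimple $k$-ring, then $\mathcal R[1]$ is semisimple.*

*Proof.* (a) Use the notation of (3). Let $k=1$. By (3), the Hom spaces of $\mathcal A$ are finite dimensional. Given an endomorphism $u$ in $\mathcal A$, choose $v$ with $g(u)\,v\,g(u)=g(u)$. Then $w=t\,f(v)\,s$ satisfies $uwu=u$. A finite dimensional algebra with this property is semisimple.

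For $k\ge2$, the Hom categories of $\mathcal A$ are semisimple by (3) and induction. Each $1$-morphism $\psi$ is a condensate of $fg(\psi)$ in the arrow category, so Lemma 14(b) applies.

(b) Given objects $Y,Y'$, Lemma 13 provides finite sums $X,X'$ of generators with $Y\lhd X$ and $Y'\lhd X'$. Two applications of (a) show that $\mathrm{Hom}(Y,Y')$ is semisimple. For $\psi\colon Y\to Y'$, the composite $X\to Y\to Y'\to X'$ has both adjoints, by Lemmas 13 and 14(a). So does $\psi$, by Lemma 14(c) and its opposite.

(c) Regard objects of $\mathcal R$ as $1$-morphisms of $\mathcal R[1]$, and use Lemmas 13 and 14(a). ∎

## 5. Graded extensions

For a $k$-ring $\mathcal R$, let $\mathrm{br}(\mathcal R)$ be the connective spectrum of invertible $\mathcal R$-modules in $\mathbf C_k$. Its loop space is the space of invertible objects of $\mathcal R$. In particular,
$$\pi_{i+1}\mathrm{br}(\mathcal R[1])=\pi_i\mathrm{br}(\mathcal R)\ \ (i\ge0),\qquad \pi_{i+1}\mathrm{br}(\mathcal R)=\pi_i\mathrm{br}(\Omega\mathcal R)\ \ (i\ge1).$$

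**Definition 17 (Graded extension).** Let $\Gamma$ be an abelian group. A map of spectra $\xi\colon H\Gamma\to\mathrm{br}(\mathcal S)$ is a symmetric monoidal functor $\gamma\mapsto\mathcal S_\gamma$, from $\Gamma$ to $\mathcal S$-modules. Its colimit, $\bigoplus_\gamma\mathcal S_\gamma$, is a commutative $\mathcal S$-algebra, which we call a *graded extension* of $\mathcal S$.

This is a Thom object, and we use its universal property; see [AB] and [CCRY, §7].

$(**)$ *For a commutative $\mathcal S$-algebra $\mathcal R$, the space of $\mathcal S$-algebra maps $\bigoplus_\gamma\mathcal S_\gamma\to\mathcal R$ is the space of null-homotopies of $H\Gamma\to\mathrm{br}(\mathcal S)\to\mathrm{br}(\mathcal R)$.*

**Lemma 18.** *Let $k\ge2$. A graded extension $\mathcal R$ of a semisimple $k$-ring $\mathcal S$ is semisimple, and $\Omega\mathcal R=\Omega\mathcal S$.*

*Proof.* The unit lies in $\mathcal S_0=\mathcal S$, and there are no non-zero morphisms between different degrees. An object $x\in\mathcal S_\gamma$ is a $1$-morphism $\mathcal S\to\mathcal S_\gamma$ of $\mathcal S[1]$, so it has a right adjoint by Lemma 16. After base change, $x\otimes-\colon\mathcal R\to\mathcal R$ has an $\mathcal R$-linear right adjoint. Hence $x$ is dualisable.

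For $x,x'$ of the same degree, $\mathrm{Hom}(x,x')\simeq\mathrm{Hom}_{\mathcal S}(1,x'\otimes x^\vee)$ is semisimple. Every $1$-morphism factors as $x\to x'\otimes x^\vee\otimes x\to x'$. Each factor is a morphism of $\mathcal S$ tensored with an object, so it has both adjoints. ∎

For $k=2$, the next result is essentially that of Johnson-Freyd and Yu [JFY].

**Proposition 19.** *Let $k\ge2$, and let $\mathcal R$ be a semisimple $k$-ring with $\Omega^{k-1}\mathcal R$ equal to $\mathbf{Vect}$ or $\mathbf{sVect}$. Then $\mathcal R$ is a graded extension of $(\Omega\mathcal R)[1]$.*

*Proof.* Call an object or morphism $X$ *simple* if $\Lambda(X)=\kappa$. Splitting idempotents writes every object as a finite sum of simple ones.

*Step 1: if $Y$ is simple and $\mathrm{Hom}(X,Y)\ne0$, then $Y\lhd X$.* We prove this for parallel $j$-morphisms, by downward induction on $j$. For $j=k-1$, it is ordinary semisimplicity. For smaller $j$, take a non-zero $f\colon X\to Y$, with right adjoint $g$. The counit $fg\to\mathrm{id}_Y$ is non-zero, by the triangle identity, and $\mathrm{id}_Y$ is simple. By induction $\mathrm{id}_Y\lhd fg$, as required.

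*Step 2: a tensor product of simple objects is simple.* For an object $X$, let $u_1\colon1\to X^\vee\otimes X$ be the coevaluation. Let $u_{j+1}\colon1\to u_j^Ru_j$ be the unit of the adjunction for $u_j$. By adjunction, $\Lambda(X)=\Lambda(u_1)=\dots=\Lambda(u_{k-1})$. This is the even part of the algebra
$$s(X)=u_{k-1}^Ru_{k-1}\in\Omega^{k-1}\mathcal R.$$
Tensor products of adjunctions are adjunctions, so $s(X\otimes Y)\cong s(X)\otimes s(Y)$. It remains to show that $s(X)$ has no odd part.

Let $x\in s(X)$ be odd. The elements $x\otimes x\otimes1$ and $1\otimes x\otimes x$ anticommute. They also commute, as they lie in $\Lambda(X^{\otimes3})$. Their product, $x\otimes x^2\otimes x$, is therefore zero, so $x^2=0$. Then $x\otimes x$ is nilpotent in the commutative semisimple algebra $\Lambda(X^{\otimes2})$, so $x=0$.

*Step 3: the grading.* For simple objects, write $X\sim Y$ if $\mathrm{Hom}(X,Y)\ne0$. Adjoints make this relation symmetric. By Step 1, it means that $Y\lhd X$. It is therefore an equivalence relation, and is compatible with tensor products. The coevaluation gives $1\sim X^\vee\otimes X$. So the classes form an abelian group $\Gamma$.

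Let $\mathcal R_\gamma$ be generated by the class $\gamma$, or equivalently by any one member of it. Then $\mathcal R=\bigoplus_\gamma\mathcal R_\gamma$ and $\mathcal R_0=(\Omega\mathcal R)[1]$.

We claim that $\mathcal R_\gamma\otimes_{\mathcal R_0}\mathcal R_{\gamma'}\to\mathcal R_{\gamma+\gamma'}$ is an equivalence. Choose simple objects $X,Y$ in the two classes. Both sides are generated by $X\otimes Y$, so it suffices that
$$\mathrm{End}(X)\otimes_{\Omega\mathcal R}\mathrm{End}(Y)\to\mathrm{End}(X\otimes Y)$$
be invertible. We have $\mathrm{End}(X)=\mathrm{Hom}(1,X^\vee\otimes X)$, with $X^\vee\otimes X\in\mathcal R_0$, and likewise for $Y$. On $\mathcal R_0$, the functor $\mathrm{Hom}(1,-)$ is the inclusion of dualisable $\Omega\mathcal R$-modules, which is symmetric monoidal. This proves the claim.

*Step 4: coherence.* The $\mathcal R_0$-modules over $\mathcal R$ form a symmetric monoidal $\infty$-category, since $\mathcal R$ is a commutative algebra. The inclusions $\mathcal R_\gamma\to\mathcal R$ are fully faithful, hence monomorphisms. Their mapping spaces in this $\infty$-category are contractible for equal degrees and empty otherwise. By Step 3, they span a full symmetric monoidal subcategory equivalent to $\Gamma$.

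This gives a map $H\Gamma\to\mathrm{br}(\mathcal R_0)$, and a map of commutative algebras from its colimit to $\mathcal R$. The latter is an equivalence, by Step 3. ∎

## 6. The construction of the target

Let $\mathbb I$ be the character dual of the sphere spectrum, so that $[X,\mathbb I[j]]=\mathrm{Hom}(\pi_jX,\kappa^\times)$. If $\Omega^k\mathcal R=\kappa$, then $\pi_{k+1}\mathrm{br}(\mathcal R)=\kappa^\times$. The identity of this group defines a map
$$\theta_{\mathcal R}\colon\mathrm{br}(\mathcal R)\to\mathbb I[k+1].$$

**Theorem 20.** *There are $k$-rings $\mathcal W_k$, semisimple for $k\geq1$, with $\mathcal W_0=\kappa$ and $\Omega\mathcal W_k=\mathcal W_{k-1}$, such that $\theta_{\mathcal W_k}$ is injective on $\pi_0$ and bijective on $\pi_i$ for $i\ge1$. Moreover $\mathcal W_1=\mathbf{sVect}$ and $\mathcal W_2=\mathbf{sVect}[1]$.*

In particular, the Picard spectrum of $\mathcal W_k$ is the connective cover of $\mathbb I[k]$.

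*Proof.* The case $k=0$ is clear. Suppose $\mathcal W_{k-1}$ given, and put $\mathcal S=\mathcal W_{k-1}[1]$. Then $\theta_{\mathcal S}$ is injective on $\pi_1$ and bijective above. So the connective cover of its fibre is an Eilenberg–Mac Lane spectrum, $H\Gamma_k$. Define $\mathcal W_k$ to be the graded extension given by $H\Gamma_k\to\mathrm{br}(\mathcal S)$. Then $\Omega\mathcal W_k=\mathcal W_{k-1}$, so $\theta_{\mathcal W_k}$ is bijective on $\pi_i$ for $i\ge2$.

*The group $\pi_1$.* Let $C$ be the cofibre of $H\Gamma_k\to\mathrm{br}(\mathcal S)$. The null-homotopy provided by $(**)$ gives maps
$$C\to\mathrm{br}(\mathcal W_k)\to\mathbb I[k+1],$$
and the composite is bijective on $\pi_1$, by the definition of $\Gamma_k$.

An element of $\pi_1C$ is a degree $\gamma$ together with an equivalence $\mathcal S\to\mathcal S_\gamma$. It maps to the image of $1$, an invertible object of $\mathcal W_k$. Every invertible object $x$ arises in this way, because $\Lambda(x)=\kappa$ forces $x$ to lie in a single degree. So the first map is onto on $\pi_1$, and the second is bijective there.

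*The case $k=1$.* The spectrum $\mathrm{br}(\mathbf{Vect})$ has $\pi_0=\pi_1=0$. Hence $\Gamma_1=\mathbb Z/2$ and $\mathcal W_1=\mathbf{Vect}\oplus\mathbf{Vect}$. The new invertible object is detected by $\theta$, so its self-braiding is $-1$. Thus $\mathcal W_1=\mathbf{sVect}$.

The group $\pi_0\mathrm{br}(\mathbf{sVect})$ is the Brauer–Wall group $\mathbb Z/2$, generated by the Clifford algebra $\mathrm{Cl}_1$. The swap of $\mathrm{Cl}_1\otimes\mathrm{Cl}_1$ is implemented by an odd element. So the Hopf map carries $\mathrm{Cl}_1$ to the odd line, and $\theta$ is injective on $\pi_0$.

*The group $\pi_0$, for $k\ge2$.* The ring $\mathcal W_k$ is semisimple, by Lemmas 16 and 18. Let $K$ be the kernel of $\theta_{\mathcal W_k}$ on $\pi_0$. The connective cover of the fibre is then $HK$. Let $\mathcal R$ be the graded extension of $\mathcal W_k$ given by $HK\to\mathrm{br}(\mathcal W_k)$.

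By Lemma 18 and Proposition 19, $\mathcal R$ is also a graded extension of $\mathcal S$, given by some $\xi\colon H\Gamma\to\mathrm{br}(\mathcal S)$. Since $[H\Gamma,\mathbb I[k+1]]=0$, the map $\xi$ lifts to $H\Gamma_k$. It therefore becomes null in $\mathrm{br}(\mathcal W_k)$, and $(**)$ gives an $\mathcal S$-algebra map $\rho\colon\mathcal R\to\mathcal W_k$.

Again by $(**)$, the homotopy classes of $\mathcal S$-algebra endomorphisms of $\mathcal W_k$ form a torsor under
$$[H\Gamma_k[1],\mathrm{br}(\mathcal W_k)]=[H\Gamma_k,\mathbb I[k]]=0 .$$
So $\rho$ restricts to the identity of $\mathcal W_k$, up to homotopy. Applying $(**)$ over $\mathcal W_k$ shows that $HK\to\mathrm{br}(\mathcal W_k)$ is null. This map is injective on $\pi_0$, so $K=0$.

*The case $k=2$.* Here $\theta_{\mathcal S}$ is bijective on $\pi_1$, so $\Gamma_2\subset\pi_0\mathrm{br}(\mathcal S)$. Let $x\in\mathcal S_\gamma$ be simple. By Step 2 of Proposition 19, $x^\vee\otimes x$ is a simple object of $\mathbf{sVect}[1]$. It is $\kappa$ or $\mathrm{Cl}_1$, so it is invertible. Hence $x$ is invertible, $\mathcal S_\gamma\simeq\mathcal S$ and $\gamma=0$. ∎

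# Chapter 3. Extended versions of a TQFT

## 7. The construction of the fully extended TQFT

We use the following standard properties of $\mathbf{Bord}_d$ [Lu, CS]. Its objects have duals, and its morphisms of degree less than $d$ have both adjoints, given by mirror images. The homotopy bicategory of $\Omega^n\mathbf{Bord}_d$ is $\mathbf{2Cob}^n$, and the homotopy category of $\Omega^{n+1}\mathbf{Bord}_d$ is $\mathbf{Cob}^{n+1}$.

Let $L_0$ send a space to the free vector space on its path components. Let $L_k$ apply $L_{k-1}$ to the Hom categories of an $(\infty,k)$-category, and then complete. It is a symmetric monoidal left adjoint to the forgetful functor on $\mathbf C_k$, and $\Omega L_k=L_{k-1}\Omega$.

The TQFT $Z$ is a map of $1$-rings from $\mathcal K=L_1\mathbf{Cob}^{n+1}$ to $\kappa[1]$. For $1\le k\le d$, define
$$\mathcal T_k=L_k(\Omega^{d-k}\mathbf{Bord}_d)\otimes_{\mathcal K[k-1]}\kappa[k].$$
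This is a pushout of $k$-rings. So, for any $k$-ring $\mathcal D$, the space $\mathrm{Map}(\mathcal T_k,\mathcal D)$ is the space of extensions of $Z$ of depth $k$ with values in $\mathcal D$. We have $\mathcal T_1=\mathbf{Vect}$, and (2) gives $\Omega\mathcal T_k=\mathcal T_{k-1}$.

**Proposition 21.** *If $O$ is semisimple, then each $\mathcal T_k$ is semisimple.*

*Proof.* Let $k\ge2$. By repeated use of (2), every iterated Hom category between bordisms in $\mathcal T_k$ is generated by bordisms. The last of these Hom categories are $1$-categories, of the form $\mathcal M\otimes_{\mathcal K}\mathbf{Vect}$. Here $\mathcal M$ is the linearised category of bordisms between two $n$-dimensional ones, and $\mathcal K$ acts by disjoint union.

Using duals and adjoints, we may identify $\mathcal M$ with the linearised category of cobordisms $\emptyset\to\Sigma$, for a closed $n$-manifold $\Sigma$. For such a cobordism $M$, the functor $\mathcal K\to\mathcal M$ given by $Y\mapsto Y\sqcup M$ has the $\mathcal K$-linear right adjoint $N\mapsto\overline M\cup_\Sigma N$. This adjunction survives base change along $Z$. Hence, in $\mathcal M\otimes_{\mathcal K}\mathbf{Vect}$,
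$$\mathrm{Hom}(M,N)=Z(\overline M\cup_\Sigma N),$$
with composition given by gluing. Every object is a retract of a finite sum of cobordisms. So this category is semisimple, by Theorem 9.

Bordisms have adjoints, so Lemma 16(b) carries semisimplicity through the successive Hom categories to $\mathcal T_k$. Its objects are dualisable by Lemma 16(c). ∎

**Proof of the Main Theorem.** Assume (1). By Propositions 21 and 19, for $2\le k\le d$ the ring $\mathcal T_k$ is a graded extension of $\mathcal T_{k-1}[1]$, by some abelian group $\Delta_k$. Consider the restriction map
$$\mathrm{Map}(\mathcal T_k,\mathcal W_k)\to\mathrm{Map}(\mathcal T_{k-1}[1],\mathcal W_k)=\mathrm{Map}(\mathcal T_{k-1},\mathcal W_{k-1}).$$
By $(**)$, each fibre is the space of null-homotopies of a map $H\Delta_k\to\mathrm{br}(\mathcal W_k)$. By Theorem 20, these are the same as the null-homotopies of its composite with $\theta$.

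The space $\mathrm{Map}(H\Delta_k,\mathbb I[k+1])$ has just one homotopy group, $\mathrm{Hom}(\Delta_k,\kappa^\times)$, in degree $k+1$. Each fibre is therefore an Eilenberg–Mac Lane space
$$K\big(\mathrm{Hom}(\Delta_k,\kappa^\times),k\big),$$
which is non-empty and connected. The space $\mathrm{Map}(\mathcal T_1,\mathcal W_1)$ is contractible, as $\mathcal T_1$ is initial. By induction, every $\mathrm{Map}(\mathcal T_k,\mathcal W_k)$ is non-empty and connected. This proves (3) and the uniqueness statement.

Applying $\Omega^n$ shows that (3) implies (2).

Finally, let $F$ be as in (2). The evaluation bimodule of $F(\Sigma)$ has both adjoints, so $F(\Sigma)$ is a finite dimensional separable superalgebra. The bimodules assigned to cobordisms are finite dimensional for the same reason. Thus $F$ takes values in $\mathcal W_2$. By adjunction, $O$ is the algebra of even endomorphisms of the module $F(D^{n+1})$, so it is semisimple. ∎

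## 8. Ordinary algebras, and Quinn's TQFT

We now return to the target $\mathbf{Mor}$ used in [FMP].

**Proposition 22.** *Let $O$ be semisimple. Then $Z$ has a once-extension with values in $\mathbf{Mor}$ if, and only if, one can choose square roots $\lambda_e$ of $\varepsilon_\Sigma(e)$, for all closed $\Sigma$ and all primitive idempotents $e\in R_\Sigma$, such that*
$$\lambda_{e\otimes e'}=\lambda_e\lambda_{e'},\qquad \varepsilon_M(\iota e)/\lambda_e\ge0\quad\text{for all }M\colon\emptyset\to\Sigma .$$

*Proof.* Let $F$ be a once-extension in $\mathbf{sMor}$. We use the standard description of the two-dimensional theory $F(\Sigma\times-)$; see [SP, §3.8]. The space $R_\Sigma$ is both the even centre of $F(\Sigma)$ and its zeroth Hochschild homology. The vector $Z(M\times S^1)$ is the class of the module $F(M)$. The class of a simple module has square norm $1$ for the form $\varepsilon_\Sigma(xy)$.

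The simple factor $eF(\Sigma)$ is Morita equivalent to $\kappa$, since the Hochschild homology of $\mathrm{Cl}_1$ is odd. It has two simple supermodules, differing by parity. Their classes are $e/\lambda$, for the two square roots $\lambda$ of $\varepsilon_\Sigma(e)$. A multiplicative choice of roots thus amounts to a choice of simple supermodules $x_e$, compatible with tensor products.

Pairing $Z(M\times S^1)$ with $e$ shows that the multiplicity space of $x_e$ in $F(M)$ has superdimension $\varepsilon_M(\iota e)/\lambda_e$. This space has a single parity, since its endomorphism superalgebra, $\iota(e)A_M$, is even. So the inequalities say exactly that all multiplicity spaces are even. If $F$ takes values in $\mathbf{Mor}$, the even simple modules are such a choice.

Conversely, given such a choice, let $F_0(\Sigma)$ be the category of finite sums of the $x_e$. Bending a cobordism $W\colon\Sigma\to\Sigma'$ gives a cobordism $\emptyset\to\overline\Sigma\sqcup\Sigma'$. Evenness for the bent cylinder says that the dual of $x_e$ is the chosen module. Evenness for the bent $W$ then says that $F(W)$ carries $F_0(\Sigma)$ into $F_0(\Sigma')$.

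These full subcategories are also preserved by the monoidal structure. So $F$ restricts to an extension with values in finite semisimple categories, or equivalently in separable algebras. ∎

A complex TQFT is *unitary* if its state spaces have inner products, compatible with tensor products, for which mirror image cobordisms give adjoint maps.

**Corollary 23.** *A TQFT whose complexification is unitary has a unique full extension to $\mathcal W_d$, and the once-extended part of this can be taken to have values in $\mathbf{Mor}$. This applies to $\mathcal Q_{\mathbf B}$ for every homotopy finite space $\mathbf B$. In that case, the once-extended part is equivalent in $\mathbf{sMor}$ to $2\mathcal Q_{\mathbf B}$.*

*Proof.* The hypotheses of the Main Theorem and of Proposition 22 can be checked over $\mathbb C$. In a unitary theory, the coproduct and counit of $A_M$ are adjoint to its product and unit. By the Frobenius relation, the adjoint of a left multiplication is again a left multiplication. So $A_M$ is a $C^*$-algebra, with $\varepsilon_M(a^*a)=\|a\|^2$. In particular, $O$ is semisimple and $\varepsilon_M$ is non-negative on central idempotents. The positive square roots satisfy Proposition 22.

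In the normalisation $s=1/2$ of [FMP], the matrices of $\mathcal Q_{\mathbf B}$ are real, and reversing a cobordism transposes them. So $\mathcal Q_{\mathbf B}$ is unitary. The bifunctor $2\mathcal Q_{\mathbf B}$ is a once-extension of it, so the last claim follows from uniqueness. ∎

**Example 24 (Superalgebras cannot be avoided).** Let $d=2q+1\ge3$, and work with unoriented manifolds. Consider the tangential structure consisting of a trivialisation of the Wu class $v_{q+1}$ and a principal $\mathbb Z/4$-bundle $a$. Its fibre is homotopy finite, and every closed $d$-manifold admits it.

By [HSV, Theorem B], the semicharacteristic $\chi_{1/2}(X)=\sum_{i\le q}\dim H_i(X;\mathbb Z/2)$, taken modulo $2$, is an SKK invariant for this structure. By [RSP], an SKK character defines an invertible super TQFT, which can be summed over structures to give a super TQFT. The state spaces of the sum are colimits of the lines of the invertible theory. We obtain a super TQFT with
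$$Z(X)=(-1)^{\chi_{1/2}(X)}\,C_X\sum_{a\in H^1(X;\mathbb Z/4)}(-1)^{\langle a\,w_{d-1},[X]\rangle},$$
where $C_X>0$ is a homotopy content factor.

For closed $Y$ of dimension $2q$, we have $\chi_{1/2}(Y\times S^1)\equiv\chi(Y)$ modulo $2$. So $Z(Y)$ has the single parity $\chi(Y)$. If $\chi(Y)$ is odd, the character being summed for $Y\times S^1$ is non-trivial, and hence $Z(Y)=0$. Thus $Z$ takes values in $\mathbf{Vect}$. There is only one class of structures on $S^{2q}$, so $\dim O\le1$, and the Main Theorem applies.

Let $M$ be $\mathbb{RP}^{2q}$ with two balls removed, and let $N$ be obtained by identifying its boundary spheres. Form $X$ from $M\times S^1$ by the same identification, together with a reflection of $S^1$. This is a circle bundle over $N$ with a section, so $\chi_{1/2}(X)\equiv\chi(N)\equiv1$.

The tangent bundle of $X$ is pulled back from $N$, so $\langle a\,w_{d-1},[X]\rangle$ is a multiple of the value of $a$ on the fibre. That value is even, because the fibre is conjugate to its inverse. Hence $Z(X)<0$. On the other hand, the gluing inserts the copairing of $R_{S^n}$, so
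$$Z(X)=\sum_e\frac{\varepsilon_M(\iota(e\otimes e))}{\varepsilon_{S^n}(e)} .$$
Under the condition of Proposition 22, every term would be non-negative. So $Z$ has no once-extension with values in $\mathbf{Mor}$. For each odd $d$, therefore, $\mathbf{sMor}$ cannot be replaced by $\mathbf{Mor}$ in the unoriented Main Theorem.

## Bibliography

[AB] O. Antolín-Camarena, T. Barthel, A simple universal property of Thom ring spectra, *J. Topol.* 12 (2019).

[ASY] A. Antinucci, D. Stockall, M. Yu, Gauge theory in the space of theories, arXiv:2612.25292.

[BDSV] B. Bartlett, C. Douglas, C. Schommer-Pries, J. Vicary, Modular categories as representations of the 3-dimensional bordism 2-category, arXiv:1509.06811.

[BM] S. Ben-Moshe, Naturality of the ∞-categorical enriched Yoneda embedding, *J. Pure Appl. Algebra* 228 (2024).

[CCRY] S. Carmeli, B. Cnossen, M. Ramzi, L. Yanovski, Characters and transfer maps via categorified traces, arXiv:2210.17364.

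[CS] D. Calaque, C. Scheimbauer, A note on the (∞,n)-category of cobordisms, *Algebr. Geom. Topol.* 19 (2019).

[DR] C. Douglas, D. Reutter, Fusion 2-categories and a state-sum invariant for 4-manifolds, arXiv:1812.11933.

[EP] P. Etingof, D. Penneys, Rigidity of non-negligible objects of moderate growth in braided categories, arXiv:2412.17681.

[FH] D. Freed, M. Hopkins, Reflection positivity and invertible topological phases, *Geom. Topol.* 25 (2021).

[FHLT] D. Freed, M. Hopkins, J. Lurie, C. Teleman, Topological quantum field theories from compact Lie groups, arXiv:0905.0731.

[FMP] J. Faria Martins, T. Porter, A categorification of Quinn's finite total homotopy TQFT with application to TQFTs and once-extended TQFTs derived from strict omega-groupoids, arXiv:2301.02491.

[FST] D. Freed, C. Scheimbauer, C. Teleman, Fully local Reshetikhin–Turaev theories, arXiv:2601.05518.

[GH] D. Gepner, R. Haugseng, Enriched ∞-categories via non-symmetric ∞-operads, *Adv. Math.* 279 (2015).

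[GJF] D. Gaiotto, T. Johnson-Freyd, Condensations in higher categories, arXiv:1905.09566.

[Ha] Y. Harpaz, Ambidexterity and the universality of finite spans, *Proc. London Math. Soc.* 121 (2020).

[Hi] V. Hinich, Colimits in enriched ∞-categories and Day convolution, *Theory Appl. Categ.* 39 (2023).

[HSV] R. Hoekzema, L. Stehouwer, S. Veselá, SKK groups of manifolds and non-unitary invertible TQFTs, arXiv:2504.07917.

[JFR] T. Johnson-Freyd, D. Reutter, work announced in lectures under the title *The universal target category*.

[JFY] T. Johnson-Freyd, M. Yu, Fusion 2-categories with no line operators are grouplike, arXiv:2010.07950.

[Lim] G. Lim, All once-extended 3D TQFTs are Reshetikhin–Turaev theories, arXiv:2608.26068.

[Lu] J. Lurie, On the classification of topological field theories, arXiv:0905.0465.

[MS] G. Moore, G. Segal, D-branes and K-theory in 2D topological field theory, arXiv:hep-th/0609042.

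[MW] J. McNamara, Z. Wang, Wormholes as red herrings: reflection positivity and the reconstruction of unitary quantum field theories, arXiv:2607.01322.

[Q] F. Quinn, Lectures on axiomatic topological quantum field theory, in *Geometry and Quantum Field Theory*, Amer. Math. Soc., 1995.

[Ra] M. Ramzi, Dualizable presentable ∞-categories, arXiv:2410.21537.

[Re] D. Reutter, Semisimple 4-dimensional topological field theories cannot detect exotic smooth structure, arXiv:2001.02288.

[RSP] D. Reutter, C. Schommer-Pries, Semisimple field theories detect stable diffeomorphism, arXiv:2206.10031.

[RZ] D. Reutter, M. Zetto, Enriched ∞-categories as marked module categories, arXiv:2501.07697.

[SP] C. Schommer-Pries, The classification of two-dimensional extended topological field theories, arXiv:1112.1000.

[St] L. Stehouwer, Is Crane–Yetter fully extended?, arXiv:2506.04864.
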